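\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ns}{{}^*}
\newcommand{\st}{\operatorname{st}}

\title{A Szemer\'edi theorem for products of two linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for any distinct integers $a_1,b_1,\dots,a_d,b_d$, every set of positive multiplicative density contains a configuration $k(m+a_jn)(m+b_jn)$, $j=1,\dots,d$. For finite colourings one can add the term $kmn$ when the coefficients are non-zero. The underlying multiple recurrence theorem holds for every measure preserving action of $(\N,\times)$ and every $d$. The proof combines a nilsequence structure theorem for arbitrary multiplicative actions with an entropy bound coming from a random walk on factorizations.
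\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of main results}

A set $E\subset\N$ has \emph{positive multiplicative density} if it has positive upper density along some F{\o}lner sequence of $(\N,\times)$. Every finite colouring has a colour class with this property. Linear patterns in colourings are governed by Rado's theorem \cite{Rado}, and Bergelson \cite{Be} deduced from Szemer\'edi's theorem that sets of positive multiplicative density contain arbitrarily long arithmetic progressions.

Much less is known about patterns
\begin{equation}\label{eq:pattern}
kP_1(m,n),\ \dots,\ kP_d(m,n),
\end{equation}
where the $P_j$ are binary quadratic forms. For $d=3$ these parametrize homogeneous quadratic equations, such as the Pythagorean equation in the problem of Erd\H{o}s and Graham \cite{Gr}. For $d=2$ the spectral theorem turns the question into one about multiplicative functions, and many cases were settled by Frantzikinakis and Host \cite{FH} and by Frantzikinakis, Klurman and Moreira \cite{FKM,FKM2}.

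For $d\geq3$ no such reduction is available, and the known results restrict the colouring. Pythagorean triples were found in all $2$-colourings in \cite{HKM} (see also \cite{Leng}), in pretentious systems by Frantzikinakis and Mountakis \cite{FM}, and in Kronecker systems by Azevedo and Moreira \cite{AM}. Frantzikinakis \cite{Fr} treated three-term patterns that factor into linear forms, for finitely generated actions. For arbitrary sets, Leng, McNamara and Mountakis solved $x^2+y^2w^2=z^2$, which has an additional variable (see \cite[Section 1]{Fr}).

In this paper we allow arbitrary sets and any number of terms, provided the forms are reducible and pairwise coprime.

\begin{theorem}\label{thm:main}
Let $d\in\N$ and let $a_1,b_1,\dots,a_d,b_d$ be distinct rational numbers. If $E\subset\N$ has positive multiplicative density, then there exist $k,m,n\in\N$ such that
$$k(m+a_jn)(m+b_jn)\in E\qquad\text{for all }j=1,\dots,d.$$
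\end{theorem}

For instance, $E$ contains $k(m^2-n^2),k(m^2-4n^2),\dots,k(m^2-d^2n^2)$. There is also an analogue of Brauer's extension of van der Waerden's theorem.

\begin{theorem}\label{thm:brauer}
Let $a_1,b_1,\dots,a_d,b_d$ be distinct non-zero rational numbers. For every finite colouring of $\N$ there exist $k,m,n\in\N$ such that $kmn$ and all the numbers $k(m+a_jn)(m+b_jn)$ are natural numbers of the same colour.
\end{theorem}

In both theorems $n/m$ can be taken arbitrarily small. The three-term cases have the following consequence.

\begin{corollary}\label{cor:conic}
Let $Q\in\Z[x,y,z]$ be a non-degenerate quadratic form with non-zero diagonal coefficients. Suppose that $Q(x,y,0)$, $Q(x,0,z)$ and $Q(0,y,z)$ have non-zero square discriminants. Then $Q=0$ has a monochromatic solution with distinct $x,y,z$ in every finite colouring of $\N$ if and only if $Q$ vanishes at a non-zero point of $\{0,1\}^3$. If $Q(1,1,1)=0$, then every set of positive multiplicative density contains such a solution.
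\end{corollary}

An example is $(x-z)(x-6z)=y(y-z)$. Our results do not cover $x^2+y^2=z^2$, whose parametrization contains the irreducible form $m^2+n^2$.

\subsection{Ergodic interpretation}

A \emph{multiplicative system} $(X,\mu,T)$ is a measure preserving action of $(\N,\times)$ on a probability space. Passing to the natural extension, we assume that $(\Q_{>0},\times)$ acts, and we put $T_{-y}=T_y$. By Furstenberg's correspondence principle (see \cite{Be}), and after rescaling $n$ to clear denominators, Theorem \ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:ergodic}
Let $P_j(m,n)=(m+a_jn)(m+b_jn)$, where $a_1,b_1,\dots,a_d,b_d$ are distinct integers. Let $(X,\mu,T)$ be any multiplicative system and let $\mu(A)>0$. Then there exist $m,n\in\N$, with $n/m$ arbitrarily small, such that
$$\mu\big(T_{P_1(m,n)}^{-1}A\cap\dots\cap T_{P_d(m,n)}^{-1}A\big)>0.$$
\end{theorem}

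\begin{proof}[Proof of Theorem \ref{thm:brauer}]
Fix $\epsilon>0$. By compactness and homogeneity it suffices to colour $\Q_{>0}$ and to find $y$ and $0<t<\epsilon$ with $yt,yP_1(1,t),\dots,yP_d(1,t)$ of one colour. We induct on the number $r$ of colours, the case $r=1$ being trivial. By compactness there is a finite set $S\subset\Q_{>0}$ such that every $(r-1)$-colouring of $S$ contains such a configuration.

Let $E$ be a colour class of positive density and let $A$ correspond to it. Fix a large integer $\lambda$. By the pigeonhole principle there are distinct integers $i_s$, $s\in S$, such that $\bigcap_sT_{\lambda^{i_s}}^{-1}A$ has positive measure. As $\lambda$ is large, the numbers $s\lambda^{-i_s}a_j$ and $s\lambda^{-i_s}b_j$ are all distinct. Applying Theorem \ref{thm:ergodic} to this intersection, we find $y$ and an arbitrarily small $t>0$ with $y\lambda^{i_s}P_j(1,s\lambda^{-i_s}t)\in E$ for all $s$ and $j$. If $yst\in E$ for some $s\in S$ we are done. Otherwise $ytS$ receives only $r-1$ colours.
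\end{proof}

\subsection{Parametrizations}

We deduce Corollary \ref{cor:conic}. The conic $Q=0$ is parametrized by three binary quadratic forms. Each has two distinct rational roots, and no root is shared because the diagonal coefficients are non-zero.

If $Q(1,1,1)=0$, we let this point correspond to $(m,n)=(1,0)$ and apply Theorem \ref{thm:main}. If, say, $Q(1,0,1)=0$, then we can choose the parameters so that the forms are $(m+a_1n)(m+b_1n)$, $mn$ and $(m+a_2n)(m+b_2n)$, and Theorem \ref{thm:brauer} applies. The three values are distinct when $n/m$ is small.

If $Q$ has no non-trivial zero in $\{0,1\}^3$, colour by the last non-zero digit in a large prime base $p$. A monochromatic solution, divided by a power of $p$, would be congruent modulo $p$ to a non-zero multiple of a non-zero point of $\{0,1\}^3$. This is impossible for large $p$.

\subsection{Averaging schemes}

Write $u=(m,n)$ and $P_j=L_{2j-1}L_{2j}$, with $L_i$ linear. We average $u$ logarithmically over a thin sector and a subgroup of $\Z^2$ on which all the $L_i(u)$ are close to $m$. We also \emph{plant} prime factors: we choose random primes $p_1,\dots,p_{2d}$ of the same size and condition on $p_i\mid L_i(u)$ for all $i$. By the Tur\'an--Kubilius inequality this hardly affects any single $L_i(u)$, but it provides the first step of the random walk described below. The precise definition is in Section \ref{sec:reduction}.

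\subsection{Main novelties}

We first split $1_A$ into a part whose orbit sequences $m\mapsto F(T_mx)$ are limits of nilsequences, and a part whose orbit sequences are Gowers uniform (Lemma \ref{lem:structure}). A decomposition of this type was obtained in \cite{Fr} for finitely generated actions, where nilsequences are not needed.

The main step is to discard the uniform part. After a change of variables it is evaluated at $T_{mn}x$, and for fixed $n$ many such values behave like independent random variables. We show that the product of the other $d-1$ factors, at all of these points, can be computed from far fewer bits. Correlation is then impossible. This is in the spirit of the use of the Pinsker factor in \cite{DL} and of Tao's entropy decrement argument \cite{Tao}.

To get the compression, we repeatedly express one factor through the others and then refactor each product $z_1z_2$. There are many refactorizations that keep $z_1/z_2$ bounded, by the pigeonhole argument familiar from the study of close divisors \cite{MT}. We use this freedom to steer many different starting points into one small set, while each individual walk remains typical.

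\section{Background}

\subsection{Ultraproducts}

Fix a multiplicative system and a non-principal ultrafilter $\mathcal U$ on $\N$. Ultrapowers are marked with a star and carry Loeb measures. We use internal liftings and Keisler's Fubini theorem freely, and we extend bounded functions from $X$ to $\ns X$ by taking standard parts. All functions are real valued, and all parameters that tend to infinity are standard. Let $\mathbf H\in\ns\N$ be the class of the sequence $(H)_{H\in\N}$.

A \emph{block} is an interval $I=(N,2N]$ with $N=2^i$ and $\mathbf H\leq i<2\mathbf H$. We give the set of blocks the uniform measure. Let $\Omega=\ns X\times(2^{\mathbf H},2^{2\mathbf H}]$, with the probability measure in which $m$ has weight proportional to $1/m$.

Let $Y$ be the set of pairs $(x,z)$ with $x\in\ns X$, $z\in\bigcup_{q\in\N}q^{-1}\ns\Z^2$ and $2^{\mathbf H}<|z|\leq2^{2\mathbf H}$. Giving $z$ the weight $1/(\mathbf H|z|^2)$ defines a $\sigma$-finite measure $\m$. The set $Y_1$ where $z\in\ns\Z^2$ has finite measure. Let $\B$ be the $\sigma$-algebra generated by the direction $\st(z/|z|)$ and the images of $z$ in the spaces $\Q_p^2$. On $Y_1$ these coordinates are independent and Haar distributed. Up to null sets, $\mathrm{GL}_2(\Q)$ acts on $Y$ by
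$$g(x,z)=(T_{\det g}^{-1}x,\,gz).$$
The Radon--Nikodym derivative of $g$ is bounded and depends only on the direction. Hence the action respects conditional expectations on $\sigma$-algebras containing $\B$.

\subsection{Gowers norms and nilsequences}

Nilpotent Lie groups are connected and simply connected. A \emph{nilsequence} is a function $\st\psi(g(v)\Lambda)$, where $G/\Lambda$ is a standard filtered nilmanifold, $\psi$ is Lipschitz and $g$ is an internal polynomial sequence. Given a block $(N,2N]$, a \emph{cell} is the intersection of a coset of $q\,\ns\Z^t$, $q\in\N$, with a cube of side $\asymp N$ at distance $O(N)$ from the origin. We use the following results in limit form.

\begin{enumerate}
\item[(G1)] \emph{The inverse theorem and its converse} \cite{GTZ,GT1}. A bounded function on a block has zero $U^{s+1}$ norm if and only if it is orthogonal to all nilsequences of degree at most $s$. By a Freiman embedding, a bounded function on $I^2$ that is orthogonal to all nilsequences has zero Gowers norms.
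\item[(G2)] \emph{The generalized von Neumann theorem} \cite{GT1}. The mean over a cell of a product of bounded functions of pairwise independent linear forms vanishes if one of the functions has zero Gowers norms of all orders.
\item[(G3)] \emph{The concatenation theorem for anti-uniformity norms} \cite{TZ}. Let $Q_1,Q_2$ be internal subgroups of a hyperfinite abelian group. If, for $i=1,2$, a bounded function is orthogonal to all bounded functions with zero $U^{s}_{Q_i}$ norm, then it is orthogonal to all bounded functions with zero $U^{2s-1}_{Q_1+Q_2}$ norm.
\item[(G4)] \emph{The quantitative Leibman theorem} \cite{GT2}. Given $\psi\in C(G/\Lambda)$, $\epsilon>0$, a degree and a number of variables, there is a finite set of non-trivial horizontal characters with the following property. If the mean of $\psi(g(v)\Lambda)$ over a cell differs from $\int\psi$ by more than $\epsilon$, then for some $\eta$ in this set, each non-constant monomial of $\eta\circ g$ of degree $j$ has its coefficient in $\ns\Z+\Q+O(N^{-j})$.
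\end{enumerate}

\subsection{Primes in progressions}

We need the Landau--Page form of the prime number theorem \cite[Chapter 20]{Da}. There is $c>0$ such that for each large $R$ there is an \emph{exceptional prime} with the following property. If $q\leq e^{c\sqrt{\log R}}$ is not divisible by it, then a uniformly chosen prime in $(R,2R]$ lies in any given reduced class modulo $q$ with probability
\begin{equation}\label{eq:page}
1/\varphi(q)+O\big(e^{-c\sqrt{\log R}}\big).
\end{equation}

\section{Auxiliary results}

\subsection{Structural lemma}

Consider the internal functions on $\Omega$ that, for each $x$ and on each block, are nilsequences of degree at most $s$ and of uniformly bounded complexity. They form an algebra, which generates a $\sigma$-algebra $\mathcal N_s$. By (G1), a bounded $f$ satisfies $\E(f|\mathcal N_s)=0$ if and only if $\|f(x,\cdot)\|_{U^{s+1}(I)}=0$ for almost every $(x,I)$. We then call $f$ \emph{$s$-null}.

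For $F\in L^\infty(X)$ put $\tilde F(x,m)=F(T_mx)$. We call $F$ \emph{uniform} if $\tilde F$ is $s$-null for every $s$. We call $F$ \emph{structured} if it is the $L^2$ limit of bounded functions $F_s$ such that $\tilde F_s$ is $\mathcal N_s$-measurable.

\begin{lemma}\label{lem:structure}
Every measurable $F:X\to[0,1]$ is the sum of a uniform function and a structured function with values in $[0,1]$ and the same integral as $F$.
\end{lemma}

\begin{proof}
Let $h=\E(\tilde F|\mathcal N_s)$. We show that $h=\tilde F_s$ for some $F_s:X\to[0,1]$. The lemma then follows from martingale convergence as $s\to\infty$.

For $a\in\N$, composition with either of the maps $(x,m)\mapsto(T_ax,m)$ and $(x,m)\mapsto(x,am)$ preserves the $\mathcal N_s$-measurable functions and the $s$-null functions. The two maps have the same effect on $\tilde F$, so
\begin{equation}\label{eq:equiv}
h(T_ax,m)=h(x,am)\quad\text{almost everywhere}.
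\end{equation}
Define $F_s:X\to[0,1]$ by
\begin{equation}\label{eq:Fs}
\int F_sG\,d\mu=\int_\Omega h\tilde G\qquad\text{for all }G\in L^\infty(X).
\end{equation}
By \eqref{eq:equiv}, the mean of $h\tilde G$ on the set where the $K$-smooth part of $m$ equals $a$ does not depend on $a$. So in \eqref{eq:Fs} we may replace $\Omega$ by the set $\Omega_K$ where $m$ has no prime factor up to $K$, with normalized measure.

We claim that $\tilde F_s$ is orthogonal to every bounded $s$-null function $f$. Represent $f$ by uniformly bounded functions $f_H$ on $X\times(2^H,2^{2H}]$. For standard $H$, $K=2^{2H}$ and $a\in(2^H,2^{2H}]$, we get
$$\int f_H(x,a)F_s(T_ax)\,d\mu=\int_{\Omega_K}h(x,m)f_H(T_{m/a}x,a)=\int_{\Omega_K}h(x,am)f_H(T_mx,a).$$
Average this logarithmically over $a$. By Mertens' theorem, the law of $(x,am)$ has density $O(1)$ on $\Omega$, uniformly in $H$. Up to an arbitrarily small error, uniform in $H$, we may therefore replace $h$ by a member $\phi$ of the generating algebra. On each dyadic interval, $a\mapsto\phi(x,am)$ is made of at most two nilsequences of degree at most $s$, with complexity bounded independently of $H$. The point $T_mx$ has law $\mu$, and the $U^{s+1}$ norms of $f_H(x,\cdot)$ on dyadic intervals tend to $0$ in probability along $\mathcal U$. The claim follows from (G1).

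Thus $\tilde F_s$ is $\mathcal N_s$-measurable. Together with \eqref{eq:Fs} for $G=F_s$ and $G=F$, this gives
$$\|F_s\|_2^2=\langle h,\tilde F_s\rangle=\langle\tilde F,\tilde F_s\rangle=\langle F,F_s\rangle=\langle h,\tilde F\rangle=\|h\|_2^2,$$
and hence $h=\tilde F_s$.
\end{proof}

\begin{corollary}\label{cor:twovar}
If $F$ is structured, then for almost every $(x,I)$ the function $w\mapsto F(T_{w_1w_2}x)$ is a limit of nilsequences in $L^2(I^2)$.
\end{corollary}

\begin{proof}
We may assume that $\tilde F$ is $\mathcal N_s$-measurable. Since $T_{w_1}$ and $T_{w_2}$ preserve the measure, almost every horizontal and vertical slice is a limit of nilsequences of degree at most $s$. Embed $I$ in a cyclic group of comparable size, apply (G3) to the two coordinate axes, and use (G1).
\end{proof}

\subsection{Prediction lemma}

Extend functions on a block $I=(N,2N]$ by zero. A \emph{predictor} is a linear combination of operators
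$$Kf(m)=N^{-t}\sum_{h\in\ns\Z^t}\prod_if_i\big(m+\lambda_i(h)\big),\qquad m\in I,$$
where each $f_i$ is $f$ or $1_I$, and the $\lambda_i$ are finitely many non-zero integer linear forms of total rank $t$. Constants are included, with $t=0$. If $|f|,|f'|\leq2$, then
\begin{equation}\label{eq:lip}
\|Kf-Kf'\|_\infty\leq C_K\|f-f'\|_{L^1(I)}.
\end{equation}

\begin{lemma}\label{lem:predict}
If $F$ is structured, then $\tilde F$ is a limit in $L^1(\Omega)$ of functions $K\tilde F$, where $K$ is a predictor applied on each block.
\end{lemma}

\begin{proof}
We may use the equivalent measure that is uniform on each block. The functions $K\tilde F$ form an algebra. Let $f$ be the difference between $\tilde F$ and its conditional expectation on the $\sigma$-algebra that they generate. The algebra contains the dual functions
$$m\mapsto N^{-s}\sum_{h\in\ns\Z^s}\ \prod_{\omega\in\{0,1\}^s\setminus\{0\}}\big(1_I\cdot(\tilde F-K\tilde F)\big)(x,m+\omega\cdot h).$$
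By approximation, $f$ is orthogonal to its own dual functions, so it is $s$-null for every $s$. Hence $\|f\|_2^2=\langle f,\tilde F\rangle=0$.
\end{proof}

\subsection{Graded nilmanifolds}

Fix a block $I=(N,2N]$. Let $\Theta=[1,2]\times\hat\Z$, with the product of the logarithmic and Haar probability measures. For $m\in I$ let $\theta(m)\in\Theta$ consist of $\st(m/N)$ and the residues of $m$. For $w\in I^2$ put $\theta(w)=(\theta(w_1),\theta(w_2))$.

A nilpotent group $G$ with a lattice $\Lambda$ is \emph{graded} if its Lie algebra is a direct sum of rational subspaces $\g_\alpha$, $\alpha\in\Z_{\geq0}^2\setminus\{0\}$, with $[\g_\alpha,\g_\beta]\subset\g_{\alpha+\beta}$. Let $\delta_w$ be the endomorphism that multiplies $\g_\alpha$ by $w^\alpha=w_1^{\alpha_1}w_2^{\alpha_2}$. Adapting a notion from \cite{GT3}, we call $\xi=\exp\sum_\alpha X_\alpha\in\ns G$ \emph{irrational} if
$$\eta(X_\alpha)\notin\ns\Z+\Q+O(N^{-|\alpha|})$$
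for every $\alpha$ and every non-zero rational functional $\eta$ on $\g_\alpha$ that vanishes on $[\g,\g]\cap\g_\alpha$.

\begin{lemma}\label{lem:tower}
Given a sequence of nilsequences on $I^2$, there are graded nilmanifolds $G_i/\Lambda_i$, irrational $\xi_i\in\ns G_i$, and graded surjections $G_{i+1}\to G_i$ sending $\Lambda_{i+1}$ into $\Lambda_i$ and $\xi_{i+1}$ to $\xi_i$, such that the $i$-th nilsequence is a continuous function of $\theta(w)$ and $\zeta_i(w):=\st(\delta_w\xi_i\Lambda_i)$.
\end{lemma}

\begin{proof}
Consider one nilsequence. After translating and conjugating, its polynomial sequence satisfies $g(0)=1$. Then $\log g(w)=\sum_\alpha w^\alpha X_\alpha$, with $X_\alpha$ in the $|\alpha|$-th term of the filtration. The polynomials of this shape form a graded Lie algebra, $g$ defines an element $\xi$ of the ultrapower of its group, and evaluation at $(1,1)$ maps $\delta_w\xi$ to $g(w)$. So the nilsequence is a continuous function of $\delta_w\xi\Lambda$ on a graded nilmanifold.

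Take the product with $(G_{i-1},\xi_{i-1})$ and call the result $(G,\xi)$. Suppose that $\xi$ is not irrational, so that $\eta(X_\alpha)=r+s$ with $r\in\ns\Z+\Q$ and $s=O(N^{-|\alpha|})$. As $\xi_{i-1}$ is irrational, $\eta$ does not descend to $G_{i-1}$. Hence the kernel of the projection contains a rational $Z\in\g_\alpha$ with $\eta(Z)=1$. Write $\xi=\exp(sZ)\xi'\exp(rZ)$. Then $\xi'$ lies in the graded subgroup $\ker\eta$, which still maps onto $G_{i-1}$, and $\xi'$ maps to $\xi_{i-1}$.

The factor $\exp(sw^\alpha Z)$ is a continuous function of $w/N$, and $\exp(rw^\alpha Z)\Lambda$ is periodic in $w$. So we may replace $(G,\xi)$ by $(\ker\eta,\xi')$, with a smaller lattice. The dimension has dropped, so this process ends.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $\xi$ be irrational and let $W_1,\dots,W_s:\Z^t\to\Z^2$ be linear maps. Suppose that no monomial occurs in both $W_i(v)^\alpha$ and $W_{i'}(v)^{\alpha'}$ when $\alpha\neq\alpha'$ and $\g_\alpha,\g_{\alpha'}\neq0$. Let $J\subset G^s$ be the group generated by the images of the homomorphisms $\iota_v(g)=(\delta_{W_i(v)}g)_{i\leq s}$, $v\in\Z^t$. Then $\iota_v(\xi)$ is equidistributed in $J/(J\cap\Lambda^s)$ on every cell.
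\end{lemma}

\begin{proof}
Let $\eta$ be a non-trivial horizontal character of $J$. Each coefficient of the polynomial $v\mapsto\eta(\iota_v(\exp\sum X_\alpha))$ is a rational functional of a single $X_\alpha$, and it vanishes on commutators. These functionals are not all zero, by the definition of $J$. Now use irrationality and (G4).
\end{proof}

Let $\bar G$ be the quotient of $G$ by the normal subgroup generated by the $\g_\alpha$ with $\alpha_1\neq\alpha_2$, and let $\bar\Lambda$ be the image of $\Lambda$. On $\bar G$ the map $\delta_w$ depends only on $w_1w_2$.

\begin{lemma}\label{lem:swap}
Let $\xi$ be irrational and let $p\neq p'$ be primes tending to infinity. The law of $(\delta_{(pv_1,p'v_2)}\xi\Lambda,\ \delta_{(p'v_1,pv_2)}\xi\Lambda)$ on any cell tends to the relatively independent self-joining of $G/\Lambda$ over $\bar G/\bar\Lambda$.
\end{lemma}

\begin{proof}
This joining is the Haar measure of the nilmanifold of $G\times_{\bar G}G$. By (G4) and the preceding proof, it suffices to show that a non-trivial horizontal character of this group kills all the vectors $(p^{\alpha_1}p'^{\alpha_2}X,\ p'^{\alpha_1}p^{\alpha_2}X)$, $X\in\g_\alpha$, for at most one ratio $p/p'$. If it did so for two ratios, it would kill $(X,0)$ and $(0,X)$ when $\alpha_1\neq\alpha_2$, and $(X,X)$ for every $\alpha$. These vectors generate the Lie algebra.
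\end{proof}

Let $P_j=L_{2j-1}L_{2j}$ be as in Theorem \ref{thm:ergodic}. Lemma \ref{lem:equi} applies to $\bar G$ and $W_j=(L_{2j-1},L_{2j})$, $j\leq d$. Denote the resulting measure on $(\bar G/\bar\Lambda)^d$ by $\lambda_{\bar G}$. Taking $v=(1,0)$ shows that $J$ contains the diagonal.

\begin{lemma}\label{lem:removal}
Let $\psi:\Theta\times\bar G/\bar\Lambda\to[0,1]$ be continuous and let $\epsilon>0$. There is $c>0$ such that, for every graded surjection $\pi:\bar G'/\bar\Lambda'\to\bar G/\bar\Lambda$ and every continuous $\psi':\Theta\times\bar G'/\bar\Lambda'\to[0,1]$,
$$\int_\Theta\int\psi'(\theta,\cdot)^{\otimes d}\,d\lambda_{\bar G'}\,d\theta\geq c\Big(\int\psi^d-\epsilon-d\|\psi'-\psi\circ\pi\|_1\Big).$$
\end{lemma}

\begin{proof}
Average the translates of the diagonal Haar measure by the elements $h$ of a small neighbourhood of the identity in $J$. This gives a probability measure $\varrho\lambda_{\bar G}$ with $\varrho\leq1/c$ for some $c>0$, against which $\psi^{\otimes d}$ has mean at least $\int\psi^d-\epsilon$. It remains to see that $(\varrho\circ\pi)\lambda_{\bar G'}$ has Haar marginals.

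The map $J'\to J$ is onto, so measures lift $J'$-equivariantly by means of the invariant measures on its fibres. Our measure is the average of the lifts of the translated diagonals. If $h'\in J'$ lies over $h$, the corresponding lift is invariant under the conjugate by $h'$ of the diagonal copy of $\bar G'$. This group projects onto $\bar G'$ in each coordinate, so the marginals are Haar.
\end{proof}

\subsection{A coupling lemma}

\begin{lemma}\label{lem:coupling}
Let $S\subset\{0,1\}^D$ satisfy $\log|S|\geq0.23D$. There is a coupling of a uniform $\sigma\in\{\pm1\}^D$ with a uniform $\omega\in S$ such that $\langle\sigma,\omega\rangle\geq D/20$ with probability $1-O(1/D)$.
\end{lemma}

\begin{proof}
Reveal the coordinates in order. Let $q_i$ be the conditional probability that a uniform element of $S$ has $\omega_i=1$, given $\omega_1,\dots,\omega_{i-1}$, and let $t_i=\min(q_i,1-q_i)$. Set $\omega_i=1$ with probability $q_i+\sigma_it_i$. Then $\omega$ is uniform on $S$.

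Let $\mathsf h(t)=-t\log t-(1-t)\log(1-t)$. Both $\langle\sigma,\omega\rangle-\sum t_i$ and $\log|S|-\sum\mathsf h(t_i)$ are sums of $D$ martingale differences of bounded variance. Since $\mathsf h$ is concave and $\mathsf h(0.06)<0.228$, Chebyshev's inequality gives $\sum t_i\geq0.06D$, and then the result.
\end{proof}

\section{Proof of the main result}

\subsection{Reduction to two propositions}\label{sec:reduction}

Let $L_1,\dots,L_{2d}$ be pairwise independent integer linear forms and put $P_j=L_{2j-1}L_{2j}$. A \emph{weight} is a bounded probability density $\chi$ on $(Y_1,\m)$ that depends only on the direction of $u$ and on $u$ modulo a fixed integer, and that vanishes near the lines $L_i=0$. For large $R$, define a probability measure $\nu_{\chi,R}$ as follows. Choose distinct primes $p_1,\dots,p_{2d}\in(R,2R]$ uniformly, and then choose $(x,u)$ with density
$$\chi(u)\prod_{i\leq2d}p_i1_{p_i\mid L_i(u)}.$$

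\begin{proposition}\label{prop:uniform}
If one of $F_1,\dots,F_d\in L^\infty(X)$ is uniform, then for every weight $\chi$,
$$\lim_{R\to\infty}\int\prod_{j\leq d}F_j(T_{P_j(u)}x)\,d\nu_{\chi,R}=0.$$
\end{proposition}

Now take the forms of Theorem \ref{thm:ergodic}. For large $q$ let $\chi_q$ be the normalized indicator of the set where $m>0$, $1/(2q)<n/m<1/q$ and $q!\mid n$. Let $\nu_q$ be the average of the measures $\nu_{\chi_q,2^i}$, with weights proportional to $1/i$, over a finite interval of integers $i\geq q$ on which $\sum1/i\geq q$.

\begin{proposition}\label{prop:structured}
Let $F:X\to[0,1]$ be structured, with $\int F>0$. For any choice of these intervals,
$$\limsup_{q\to\infty}\int\prod_{j\leq d}F(T_{P_j(u)}x)\,d\nu_q>0.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
Decompose $1_A$ by Lemma \ref{lem:structure} and expand $\prod_j1_A(T_{P_j(u)}x)$. By Proposition \ref{prop:uniform}, we can place the interval defining $\nu_q$ so far out that the terms with a uniform factor contribute at most $1/q$. By Proposition \ref{prop:structured} the integral is then positive for infinitely many $q$. For such $q$ the intersection has positive measure for some $u\in\ns\N^2$ with $n/m<1/q$, and hence, by transfer, for some standard $u$ with $n/m<1/q$.
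\end{proof}

\subsection{Structured functions}

\begin{proof}[Proof of Proposition \ref{prop:structured}]
\emph{Step 1: admissible pairs.} Consider, for each $q$, a uniformly random block $I$ and a random pair $W=(w_1,w_2)$, jointly independent of $x$. Call $W$ \emph{admissible} if, given $I$, the following hold as $q\to\infty$, uniformly in $I$:
\begin{itemize}
\item $W\in I^2$ with probability $1-o(1)$, and its density on $I^2$ is a function of $\theta(w)$;
\item each of $w_1,w_2$ tends in total variation to the logarithmic measure on $I$;
\item the distance between $\theta(w_1)$ and $\theta(w_2)$ tends to $0$ in probability.
\end{itemize}
If a random prime equals $p$ with probability $c_p=O(1/(qp))$, then the density $\sum_pc_p\,p1_{p\mid w}$ has mean $1$ and variance $O(1/q)$. Hence the pairs $W_j=(L_{2j-1}(u),L_{2j}(u))$ are admissible under $\nu_q$, with $I$ the block of $m$.

We need two more pairs. Match up primes larger than $q$ that are congruent modulo $q!$ and have ratio $1+O(1/q)$. The reciprocal sum of the matched primes can be made infinite. So there is a random pair of distinct such primes $p,p'$, taking finitely many values, whose marginals satisfy $c_p=O(1/(qp))$. Choose $v$ with density proportional to $|v|^{-2}$ subject to $v_1>0$, $|v_2/v_1-1|<1/q$ and $v_1\equiv v_2\pmod{q!}$. Then $W'=(pv_1,p'v_2)$ and $W''=(p'v_1,pv_2)$ are admissible, with $I$ the block of $pv_1$.

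\emph{Step 2: fixing $x$ and $I$.} Suppose that the integrals tend to $0$. Write $\Phi(w)=F(T_{w_1w_2}x)$ and $\beta=\int F$, and let $\E_q$ denote expectation given $(x,I)$. By Lemma \ref{lem:predict}, choose predictors $K_i$ with $\|\tilde F-K_i\tilde F\|_1\leq4^{-i}$. We let them act on the first variable of $\Phi$.

If $W$ is admissible, then the law of $(T_{w_2}x,w_1)$ is within $o(1)$ of the measure on $\Omega$. So $|\Phi-K_i\Phi|(W)$ has mean at most $4^{-i}+o(1)$. For $i(q)\to\infty$ slowly enough, the sum
$$S_q=\sum_{i\leq i(q)}2^i\sum_W\E_q|\Phi-K_i\Phi|(W)$$
over our $d+2$ pairs therefore has bounded mean. By Markov's inequality there are $C$ and $\epsilon'_q\to0$ such that, with probability at least $\beta/4$,
\begin{equation}\label{eq:select}
S_q\leq C,\qquad\E_q\Phi(W_1)\geq\beta/2,\qquad\E_q\prod_j\Phi(W_j)\leq\epsilon'_q.
\end{equation}
Fix $(x,I)$ for which Corollary \ref{cor:twovar} holds and \eqref{eq:select} holds for infinitely many $q$, and restrict to these $q$.

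\emph{Step 3: continuous models.} Apply Lemma \ref{lem:tower} to nilsequences converging to $\Phi$. Then $\Phi$ is measurable with respect to $\theta$ and $\zeta=(\zeta_i)_i$. By Lemma \ref{lem:equi}, each $\zeta_i$ is Haar distributed and $\zeta$ is independent of $\theta$. The same holds under the law of an admissible pair.

Given $i$, approximate $\Phi$ in $L^1(I^2)$ by a function $\Psi$, bounded by $2$, that is a finite sum of products of a continuous function of $\theta$ with a continuous function of some $\zeta_{i'}$. By \eqref{eq:lip} and the law of $w_2$, a good enough approximation gives $\E_q|\Phi-K_i\Psi|(W)\ll2^{-i}+o(1)$. This bound persists when $K_i\Psi$ is replaced by $\E(K_i\Psi|\theta,\zeta)$.

Apply Lemma \ref{lem:equi} to the maps $w$ and $(w_1+\lambda_l(h),w_2)$ in the variables $(w,h)$, where the $\lambda_l$ are the forms in a term of $K_i$. It shows that the values of $\zeta$ at all these points are jointly independent of $\st((w,h)/N)$ and of the residues of $(w,h)$. So $\E(K_i\Psi|\theta,\zeta)$ is a finite sum of products of a \emph{continuous} function of $\theta$ with a bounded function of $\zeta$.

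Approximate the latter functions in $L^1$, restrict the former to the diagonal of $\Theta^2$, and truncate. After renumbering the tower, we obtain continuous functions $\psi_i:\Theta\times G_i/\Lambda_i\to[0,1]$ and numbers $\epsilon_i\to0$ such that, for each of our pairs,
\begin{equation}\label{eq:model}
\limsup_q\E_q\big|\Phi(W)-\psi_i(\theta(w_1),\zeta_i(W))\big|\leq\epsilon_i.
\end{equation}

\emph{Step 4: positivity.} Let $\bar\psi_i$ be the average of $\psi_i$ over the fibres of $G_i/\Lambda_i\to\bar G_i/\bar\Lambda_i$. Since $\Phi(W')=\Phi(W'')$, Lemma \ref{lem:swap} and \eqref{eq:model} give $\|\psi_i-\bar\psi_i\|_1\leq2\epsilon_i$. So \eqref{eq:model} holds for $\bar\psi_i$ with $3\epsilon_i$ on the right. In particular $\int\bar\psi_i\geq\beta/2-3\epsilon_i$ and $\|\bar\psi_i-\bar\psi_{i_0}\|_1\leq3\epsilon_i+3\epsilon_{i_0}$. All the points $\theta(L_l(u))$ approach each other as $q\to\infty$, so Lemma \ref{lem:equi} yields
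$$\liminf_q\E_q\prod_j\Phi(W_j)\geq\int_\Theta\int\bar\psi_i(\theta,\cdot)^{\otimes d}\,d\lambda_{\bar G_i}\,d\theta-3d\epsilon_i.$$
By Lemma \ref{lem:removal}, applied to $\bar\psi_{i_0}$ for one large $i_0$, the integral is bounded below by a positive constant for all large $i$. This contradicts \eqref{eq:select}.
\end{proof}

\subsection{Local rules}

The rest of the paper proves Proposition \ref{prop:uniform}. We may assume that $F_1$ is uniform and $|F_1|\leq1$. Changing variables, rescaling the forms and composing each $F_j$ with a fixed $T_y$, we may also assume that $L_1=m$ and $L_2=n$.

Let $g_j$ be the matrix with rows $L_{2j-1},L_{2j}$. Let $\mathcal D\subset\mathrm{GL}_2(\Q)$ be the diagonal subgroup, and let $\mathcal G\subset\mathrm{GL}_2(\Q)$ be the set of matrices with no zero entry. Pairwise independence says that $g_ig_j^{-1}\in\mathcal G$ for $i\neq j$. The function $\Phi_j(x,z)=F_j(T_{z_1z_2\det g_j}x)$ on $Y$ is $\mathcal D$-invariant, and $\Phi_j(g_j(x,u))=F_j(T_{P_j(u)}x)$.

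Let $\A_0$ be the $\sigma$-algebra of $\mathcal D$-invariant sets and put
$$\mathcal C_r=\B\vee\bigvee_{g\in\mathcal G}g^{-1}\A_r,\qquad\A_{r+1}=\A_0\cap\mathcal C_r.$$
Both sequences decrease.

\begin{lemma}\label{lem:rules}
For $r\geq1$ the function $\Phi_j^{(r)}=\E(\Phi_j|\mathcal C_{r-1})$ is $\A_r$-measurable, and
$$\int\prod_j\Phi_j\circ g_j\,d\nu_{\chi,R}=\int\Phi_1\prod_{j\geq2}\Phi_j^{(r)}\circ g_j\,d\nu_{\chi,R}.$$
\end{lemma}

\begin{proof}
The first claim holds because $\mathcal C_{r-1}$ is $\mathcal D$-invariant. Put $\Phi_j^{(0)}=\Phi_j$. In the integral of $\prod_j\Phi_j^{(r)}\circ g_j$ we can raise the superscripts to $r+1$ one at a time. Indeed, after changing variables by $g_j$, the density and all the other factors are $\mathcal C_r$-measurable. For the same reason we can replace $\Phi_1^{(r)}$ by $\Phi_1$ at the end.
\end{proof}

By approximation with simple functions, it suffices to show for some $r=r(d)$ and all $A_2,\dots,A_d\in\A_r$ that
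\begin{equation}\label{eq:goal}
\lim_{R\to\infty}\int F_1(T_{mn}x)\prod_{j\geq2}1_{A_j}(g_j(x,u))\,d\nu_{\chi,R}=0.
\end{equation}
Uniformity enters only through the next lemma. For $c\in\Q$ put $X_c(x,z)=F_1(T_{(z_1+cz_2)z_2}x)$.

\begin{lemma}\label{lem:star}
For distinct $c_1,\dots,c_s\in\Q$ we have $\E(X_{c_1}|\B,X_{c_2},\dots,X_{c_s})=0$ on $Y_1$.
\end{lemma}

\begin{proof}
Test against a monomial in $X_{c_2},\dots,X_{c_s}$, times the indicator of a sector and a residue class. After replacing $x$ by $T_{z_2}^{-1}x$ and clearing denominators, the integrand is, for each $x$, a product of bounded functions of pairwise independent linear forms. The first has zero Gowers norms for almost every $x$ and almost every dyadic scale. Apply (G2).
\end{proof}

\subsection{A random walk on factorizations}

Define $V$ and $\ell$ by $\log V=(\log R)^{1/10}=e^\ell$. We use three families of primes:
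$$\text{\emph{low}: }(\log\ell,\ \exp(\ell^{1/3})],\qquad\text{\emph{middle}: }(e^\ell,V],\qquad\text{\emph{high}: }(R,2R].$$
The exceptional prime of \eqref{eq:page} is omitted from the middle family. The reciprocals of the middle primes sum to $(1+o(1))\ell$. Every fixed prime lies outside all three families when $R$ is large.

Given $n$, a \emph{site} is a rational number $\tau=\prod p^{\tau_p}$ with $|\tau_p|\leq3$, where $p$ runs over the middle and high primes not dividing $n$. Its \emph{height} is $\|\tau\|=\sum|\tau_p|$. Let $\pi_n$ be the probability measure on sites proportional to $2^{-\|\tau\|}$. Under $\pi_n$ the exponents are independent. Each equals $-3$ with probability $1/22$ and lies in $\{\pm1,\pm2\}$ with probability $6/11$.

Draw $(x,u)$ and the planted primes from $\nu_{\chi,R}$. Discard the event, of probability $o(1)$, that some $L_i(u)$ has a high prime factor other than $p_i$. Draw $\tau$ from $\pi_n$ conditioned on
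\begin{equation}\label{eq:marks}
\tau_p=-3\ \text{ whenever }p\mid m,\qquad\tau_{p_i}=0\ \text{ for }i\geq3.
\end{equation}
Let $m_0\in[0,|n|)$ be the integer with $m\equiv\tau m_0\pmod n$.

A \emph{state} consists of vectors $\gamma\in\Z^2$ and $z\in\ns\Z^2$, a rational number $\kappa$ coprime to $n$, and $f\in\N$. We start from $\gamma=(1,0)$, $z=u$, $\kappa=\tau$, $f=1$. There are three kinds of move.
\begin{itemize}
\item A \emph{matrix move} multiplies $\gamma$ and $z$ by the same integer matrix.
\item A \emph{flip} at a prime $p\nmid n$ transfers a factor $p$ between $z_1$ and $\gamma_2$, or between $z_2$ and $\gamma_1$. It divides $\kappa$ by $p$ if the factor leaves $z$, and multiplies $\kappa$ by $p$ otherwise.
\item For a \emph{refresh}, let $e$ be the part of $z_1$ composed of low primes. Among the products of low primes in the same dyadic interval as $e$, choose $e'$ with probability proportional to $1/e'$. Replace $z_1$ by $z_1e'/e$, $\gamma$ by $(e'\gamma_1,e\gamma_2)$, and $f$ by $ef$.
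\end{itemize}
Each move preserves the following two properties:
\begin{equation}\label{eq:invariant}
fz\equiv\kappa m_0\gamma\pmod n,\qquad z=gu\ \text{ for a }g\in\mathrm{GL}_2(\Q)\text{ with first column }\frac{\kappa}{\tau f}\gamma.
\end{equation}
Flips and refreshes multiply $g$ on the left by an element of $\mathcal D$. We call $g(x,u)\in Y_1$ the \emph{position} of the state.

A \emph{shuffle} is the following combination of flips. Call a middle prime \emph{movable} if it divides $\gamma_1\gamma_2z_1z_2$ exactly once and $|\tau_p|\in\{1,2\}$. For movable $p$, let $\sigma_p$ be the sign of $\tau_p$, and let $\omega_p$ be $1$ if $p\mid\gamma_1\gamma_2$ and $0$ otherwise. Partition the possible vectors $\omega$ into \emph{classes} according to the integer part of
$$\sum_{p\mid\gamma_2z_1}\omega_p\log p-\sum_{p\mid\gamma_1z_2}\omega_p\log p.$$
Let $S$ be the class of the current $\omega$. Draw $\omega'\in S$ from its conditional law given $\sigma$ in the coupling of Lemma \ref{lem:coupling}, or uniformly if that lemma does not apply. Flip the primes at which $\omega'$ and $\omega$ differ. This changes $z_1/z_2$ and $\gamma_1/\gamma_2$ by the same bounded factor. If none of the movable primes was flipped earlier, it lowers $\|\kappa\|$ by exactly $\langle\sigma,\omega'-\omega\rangle$.

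Fix $j\geq2$ and integer matrices $M_1,\dots,M_t\in\mathcal G$. They define a \emph{branch}, as follows.
\begin{itemize}
\item At step $0$, apply $g_j$, flip $p_{2j-1}$ out of $z_1$ and $p_{2j}$ out of $z_2$, and refresh.
\item At step $i=1,\dots,t$, apply $M_i$, shuffle, and refresh.
\end{itemize}
A middle prime is \emph{seen} at a step if it divides $\gamma_1\gamma_2z_1z_2$ after the matrix move. The middle primes dividing $mn$ are seen at step $-1$. The branch \emph{fails}, and stops, as soon as one of the following happens:
\begin{itemize}
\item a middle prime is seen at two steps, or its square divides $\gamma_1\gamma_2z_1z_2$;
\item more than $5\ell$ primes are seen at one step;
\item a refresh has $e>\exp\sqrt\ell$;
\item a shuffle has $\langle\sigma,\omega'-\omega\rangle<\ell/10$.
\end{itemize}
If the branch does not fail, then its final $\kappa$ is a site and
\begin{equation}\label{eq:drift}
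\|\kappa\|\leq\|\tau\|+2-t\ell/10.
\end{equation}

\begin{lemma}\label{lem:walk}
A branch fails with probability $o(1)$ as $R\to\infty$. Moreover, there is $C$, depending only on $\chi$, the forms and $M_1,\dots,M_t$, such that for every fixed measurable $E\subset Y_1$ the final position lies in $E$ with probability at most $C\m(E)+o(1)$.
\end{lemma}

\begin{proof}
Until failure, each exponent $\tau_p$ is consulted at most once, and never at a prime dividing $mn$. So we may instead draw new independent exponents for each shuffle. Write $p=p_{2j-1}$ and $p'=p_{2j}$, and let $(\gamma^0,z^0)$ be the state after the first two flips. Then $\gamma^0=(c_1p',c_2p)$ with fixed non-zero integers $c_1,c_2$. For $i\notin\{2j-1,2j\}$ there are fixed non-zero rationals $\alpha_i,\beta_i$ with
\begin{equation}\label{eq:bilinear}
L_i(u)=\alpha_i\gamma^0_2z^0_1+\beta_i\gamma^0_1z^0_2.
\end{equation}
At the low and middle primes, $z^0$ is Haar distributed and independent of the planted primes.

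\emph{Step 1: an ideal walk.} Suppose first that $\gamma^0$ is also Haar distributed in $\prod\Z_q^2$ over the middle primes $q$, independently of $z^0$. Define $m,n$ at these primes by \eqref{eq:bilinear}, and run the walk without stopping.

Flips at primes dividing $\gamma_1\gamma_2z_1z_2$ exactly once are commuting involutions. They preserve Haar measure and the products $\gamma_2z_1$ and $\gamma_1z_2$. Given the movable primes and the orbit under their flips, $\omega$ is therefore uniform. Once we average over $\sigma$, a shuffle resamples $\omega$ uniformly in its class, so it preserves Haar measure at the middle primes. A refresh preserves Haar measure at the low primes, because the law of $e$ is proportional to $1/e$. Each of these operations acts at the other family by independent units, and the $M_i$ are invertible at both families. So the ideal walk is Haar distributed at all times.

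Consequently, with probability $1-o(1)$, at most $5\ell$ primes are seen at each step, and no square of a middle prime divides the product of the entries. Also $e\leq\exp\sqrt\ell$ with probability $1-o(1)$, since $\E\log e=O(\ell^{1/3})$.

By Chebyshev's inequality, the number of movable primes is $D=(24/11+o(1))\ell$ with probability $1-o(1)$. There are at most $D\log V+2=e^{(1+o(1))\ell}$ classes. So with probability $1-o(1)$,
$$\log|S|\geq\big(\log2-\tfrac{11}{24}-o(1)\big)D\geq0.23D.$$
As $\sigma$ is independent of $\omega$, we have $\langle\sigma,\omega\rangle=o(\ell)$ in probability. Lemma \ref{lem:coupling} now gives $\langle\sigma,\omega'-\omega\rangle\geq\ell/10$ with probability $1-o(1)$.

It remains to exclude repeated primes. A repeat between steps $-1$ and $0$ has probability $O(\sum q^{-2})=o(1)$. Suppose there has been no failure before a given refresh. Each of the $O(\ell)$ primes $q$ seen so far divides at most one entry. Since the next matrix has no zero entry, $q$ is seen at the next step only if $e'$ lies in one of four classes modulo $q$. As $e'<q$, this excludes $O(\ell)$ values of $e'$ in total.

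Each value of $e'$ has probability at most $2\ell^{-2}$, unless the dyadic interval of $e$ contains fewer than $\ell^2$ products of low primes. By Mertens' theorem $e\leq\ell^3$ has probability $o(1)$, and the remaining such intervals have total probability $O(\sum_{2^i>\ell^3}\ell^22^{-i})=o(1)$. So the ideal walk fails with probability $o(1)$.

\emph{Step 2: the true vector $\gamma^0$.} First replace $\gamma^0$ by an independent uniform pair of units at each middle prime dividing $\gamma_1^0\gamma_2^0$. If the ideal walk does not fail, these $O(\ell)$ primes are never flipped. After the replacement each of them is seen with probability $O(e^{-\ell})$. So the walk started from a uniform pair of units makes the same moves as the ideal walk, and does not fail, with probability $1-o(1)$.

Next fix $z^0$ at the low and middle primes, and fix all auxiliary random choices. Up to its first failure, the walk is then a decision tree in $\gamma^0$. It asks $O(1)$ times which new middle primes divide a linear form in $\gamma^0$ that is primitive at those primes, and it reads $\gamma^0$ modulo $q^2$ at each seen prime $q$. There are $V^{O(\ell)}$ outcomes without failure. Each prescribes $\gamma^0$ to a modulus of size $V^{O(\ell)}$, and excludes $O(1)$ lines modulo every other middle prime.

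Compute the probability of such an outcome by inclusion--exclusion, truncated by the Bonferroni inequalities at $s=\lfloor(\log V)^2\rfloor$ primes. For uniform units the truncation error is $O(\ell)^s/s!\leq e^{-s}$. The moduli and the number of residue classes involved are $\exp(O((\log V)^3))$. By \eqref{eq:page}, passing to $(c_1p',c_2p)$ changes the probability of each class by $O(\exp(-c(\log V)^5))$. These errors sum to $o(1)$ over all outcomes.

Hence the true branch fails with probability $o(1)$. Also, at the low and middle primes, its final $z$ is within $o(1)$ of Haar measure in total variation.

\emph{Step 3: the other places.} Condition on the data fixed in Step 2 and on the outcome of the tree. This determines the matrix taking $z^0$ to the final $z$, which is invertible at the high primes. Let $\Pi\asymp R/\log R$ be the number of high primes. Outside an event of probability $o(1)$, each value of $(p,p')$ has conditional probability at most $V^{O(\ell)}/\Pi^2\leq1/R$.

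Given the planted primes, $z^0$ is Haar distributed at the high primes, subject to the vanishing of \eqref{eq:bilinear} modulo $p_i$ for each $i\notin\{2j-1,2j\}$. Average over the planted primes. Expanding the square shows that the resulting density has second moment at most
$$\E\prod_{i,i'}\Big(1+O(R/\Pi^2)\cdot\#\{\text{high primes dividing }\alpha_i\beta_{i'}p\tilde p'-\alpha_{i'}\beta_ip'\tilde p\}\Big),$$
where $(\tilde p,\tilde p')$ is a conditionally independent copy of $(p,p')$. If the two pairs differ, the number in braces is non-zero and $O(R^2)$, so each factor is $1+o(1)$. They coincide with probability at most $1/R$, and then each factor is $O(\log R)$. So the second moment is $1+o(1)$. Hence the final $z$ is within $o(1)$ of Haar measure at the three families jointly.

Finally, the direction of $u$ and its coordinates at all other primes are independent of everything used so far. At these places $g$ distorts the measure by a bounded factor, because each diagonal move has bounded real ratio and involves only primes from the three families. So on $\B$, the law of the final position is at most $C\m$, up to an error $o(1)$ in total variation. The walk depends on $(x,u)$ only through $\B$. The probability of ending in $E$ is therefore the mean of $\E(1_E|\B)$ at the final position, which is at most $C\m(E)+o(1)$.
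\end{proof}

\subsection{Uniform functions}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
We prove \eqref{eq:goal}. Let $\epsilon>0$.

\emph{Step 1: decoding.} For each $j\geq2$ we build a finite tree of depth $r$, independent of $R$. A node at depth $t$ carries a set $A\in\A_{r-t}$, and the root carries $A_j$. If $t<r$, then $A\in\mathcal C_{r-t-1}$. So, outside a subset of $Y_1$ of arbitrarily small measure, $1_A$ is a function of the $\B$-coordinates and of finitely many bits $1_{A'}\circ M$, with $A'\in\A_{r-t-1}$ and $M\in\mathcal G$. We may take $M$ integral, as $\mathcal D$ contains the scalars. These pairs $(A',M)$ are the children of the node.

Run the walk along every branch of these trees. The bit of a node is the value of $1_A$ at its position, and it is not changed by flips or refreshes. The constant of Lemma \ref{lem:walk} at a node depends only on the matrices leading to that node. So we can choose the exceptional sets, level by level, so small that with probability at least $1-\epsilon-o(1)$ none of them is hit.

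Let $\mathcal E$ be the event that nothing is discarded and no branch fails. On $\mathcal E$, let $\mathsf D\in\{0,1\}$ be the value of $\prod_{j\geq2}1_{A_j}(g_j(x,u))$ computed recursively from the bits at the leaves. It is enough to prove that
\begin{equation}\label{eq:goal2}
\E\big(1_{\mathcal E}F_1(T_{mn}x)\mathsf D\big)\to0.
\end{equation}

\emph{Step 2: a common base point.} Define $c\in\Q$ by $m=\tau(m_0+cn)$, and put
$$b=\begin{pmatrix}\tau&\tau c\\0&1\end{pmatrix},\qquad y=b^{-1}(x,u)=\big(T_\tau x,(m_0,n)\big).$$
Then $F_1(T_{mn}x)=X_c(y)$. The matrix $b$ and all our random choices depend on $(x,u)$ only through $\B$. Thus, on $\mathcal E$ and for each value of $b$, the point $y$ has a $\B$-measurable density $\rho_b$ on $Y_1$. Given its $\B$-coordinates, $y$ is independent of the random choices.

On $\mathcal E$, planting multiplies the density by $O((\log R)^{2d})$, and the conditioning \eqref{eq:marks} multiplies it by at most $22^{5\ell+2d}$. So for large $R$,
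$$\rho_b\leq e^{C_0\ell}\pi_n(\tau),$$
where $C_0$ depends only on $d$.

Fix the $\B$-coordinates of $y$ and consider the $b$ with $\rho_b>0$. Each $\tau$ occurs $O(1)$ times, because $m\equiv\tau m_0\pmod n$ and $|m|\ll|n|$. Each $c$ occurs at most once. Indeed, $c$ determines $\tau/m$. By \eqref{eq:marks}, if $v_p(\tau/m)\leq-4$ then $\tau_p=-3$, and otherwise $\tau_p=v_p(\tau/m)$.

\emph{Step 3: there are few leaves.} The position of a leaf is $(gb)y$. By \eqref{eq:invariant}, the matrix $gb$ is determined by $(m_0,n)$ and the state $(\gamma,z,\kappa,f)$.

On $\mathcal E$ we have $f\leq e^{o(\ell)}$, $|\gamma|\leq R^2$ and $0<|\det(\gamma,z)|\leq e^{o(\ell)}|n|$. Up to scalars, $g$ lies in a fixed compact subset of $\mathrm{GL}_2(\R)$. So the lines through $\gamma$ and $z$ meet at an angle bounded below, and $|\gamma||z|\leq e^{o(\ell)}|n|$.

By \eqref{eq:invariant}, $(\gamma_1,fz_1)$ and $(\gamma_2,fz_2)$ are independent points of the lattice $\{(s,s'):s'\equiv\kappa m_0s\pmod n\}$, which has covolume $|n|$. For each dyadic range of $|\gamma|$ they lie in a fixed symmetric box of area $e^{o(\ell)}|n|$. A symmetric box containing two independent lattice points contains $O(\text{area}/\text{covolume})$ lattice points. Hence each $\kappa$ gives at most $e^{o(\ell)}\log R\leq e^{11\ell}$ possible states.

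Let $N(h)$ be the number of sites of height $h$, and put $Z=\sum_h2^{-h}N(h)$ and $\Delta=r\ell/10-2$. By \eqref{eq:drift}, all the leaf bits needed when $\|\tau\|=h$ belong to a single list, which depends only on $h$ and the $\B$-coordinates of $y$. Its length satisfies
$$H(h)\ll e^{11\ell}\sum_{h'\leq h-\Delta}N(h'),\qquad\text{so that}\qquad\frac1Z\sum_h2^{-h}H(h)\ll e^{11\ell}2^{-\Delta}.$$
Here and below the implied constants may depend on the trees, but not on $R$.

\emph{Step 4: conclusion.} We may assume that $d\geq2$, by adding a constant function if necessary, and that each tree has a leaf. Average $\mathsf D$ over the random choices, given $b$ and $y$. The left side of \eqref{eq:goal2} becomes
$$\int_{Y_1}\sum_h\ \sum_{b:\|\tau\|=h}\rho_b\,\vartheta_b(\mathsf s_h)\,X_c\,d\m.$$
Here $\mathsf s_h\in\{0,1\}^{H(h)}$ is the string of bits in the $h$-th list, and $\vartheta_b(\mathsf s)\in[0,1]$ is $\B$-measurable for each fixed string $\mathsf s$.

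For fixed $\mathsf s$, Lemma \ref{lem:star} and Azuma's inequality show that, given $\B$, the inner sum is subgaussian with variance parameter
$$\sum_{b:\|\tau\|=h}\rho_b^2\ll e^{2C_0\ell}4^{-h}N(h)/Z^2.$$
The expected maximum of its absolute value over all $2^{H(h)}$ strings is at most a constant times the square root of $H(h)$ times this parameter. By the Cauchy--Schwarz inequality, the left side of \eqref{eq:goal2} is therefore, in absolute value,
$$\ll e^{C_0\ell}\int_{Y_1}\sum_h\Big(\frac{2^{-h}N(h)}Z\Big)^{1/2}\Big(\frac{2^{-h}H(h)}Z\Big)^{1/2}d\m\ll e^{(C_0+6)\ell}\,2^{-r\ell/20}.$$
This tends to $0$ if $r\geq30(C_0+6)$, a condition that depends only on $d$. This proves \eqref{eq:goal2} and completes the proof.
\end{proof}

\end{document}
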